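\documentclass[a4paper]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage[all]{xy}
\usepackage{amssymb, amsthm, amsmath}

\theoremstyle{plain}
\newtheorem*{thmx}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cGW}{\mathcal{GW}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Diff}{Diff}
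\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sect}{Sect}
\DeclareMathOperator{\Conc}{Conc}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Extended surgery theory for families of even-dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kreck and Nagy classify even-dimensional manifolds by combining bordism with a form on the middle homology. We prove a counterpart of this classification for families. To a compact $2q$-manifold with a $q$-connected tangential structure over a space $B$ we attach a \emph{spectral Q-form}, an object of stable homotopy theory over $B$. For $q \geq 3$ we show that the homotopy fibre of the map from the moduli space of manifolds to the moduli space of spectral Q-forms is, through degree $q-3$, the loop space of the hermitian K-theory of $\Sph[\Omega B]$. There is no assumption on the genus or on the fundamental group.

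This gives a surgery exact sequence for diffeomorphism groups, rather than block diffeomorphism groups, of all even-dimensional manifolds. It is valid up to about half of the dimension, whereas Igusa's stability theorem reaches about a third.

As an application, we extend Farrell and Hsiang's rational computation for aspherical manifolds to this range in even dimensions. We also obtain a diffeomorphism classification from a normal type of about a third of the dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Diffeomorphism classes of manifolds are the components of a moduli space, the disjoint union of the classifying spaces $B\Diff(W)$. Its fundamental groups are mapping class groups, and its higher homotopy groups record smooth bundles over spheres.

In dimension $2q$ this space is well understood once connected sums with $S^q \times S^q$ are allowed. Kreck \cite{Kreck} showed that its components are then described by bordism. Galatius and Randal-Williams \cite{GRW} showed that its homology is then described by a Thom spectrum. It remains to understand what is lost by stabilising. For the set of components, Nagy found the following answer.

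\begin{thmx}[Nagy \cite{Nagy}]
Let $q \geq 4$ be even, and let $B$ be simply-connected with $H_q(B)$ free. Suppose that $f_i : M_i \rightarrow B$ $(i=0,1)$ are normally bordant normal $(q{-}1)$-smoothings of closed $2q$-manifolds. If the Q-forms $(H_q(M_i), \lambda_{M_i}, H_q(f_i))$ are isomorphic, then $M_0$ and $M_1$ are diffeomorphic.
\end{thmx}

We give an answer for the moduli space itself, in degrees up to about $q$, for every fundamental group and for both parities of $q$.

Let $\theta$ be an $n$-dimensional vector bundle over a connected space $B$. Let $P$ be a closed $(n{-}1)$-manifold, possibly empty, with a bundle map $TP \oplus \R \rightarrow \theta$. A \emph{$\theta$-manifold} is a compact manifold $W$ with $\partial W = P$ and an extension of this bundle map to $TW \rightarrow \theta$. The underlying map $W \rightarrow B$ is its \emph{structure map}. For $n=2q$ we consider the moduli space
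\[
\cM = \bigsqcup_{[W]} \Bun^q_{\partial}(TW,\theta) /\!\!/ \Diff_{\partial}(W)
\]
of $\theta$-manifolds with $q$-connected structure map. Every compact connected $2q$-manifold occurs for some $\theta$, for instance for its tangential $q$-type or for its own tangent bundle.

The \emph{spectral Q-form} $E(W)$ has three parts (see Sections \ref{s:alg} and \ref{s:mfd}): the fibrewise suspension spectrum $C_W$ of $W \rightarrow B$, its augmentation, and a quadratic refinement of the diagonal of the Pontryagin--Thom class. They take the place of $H_q(M)$, $H_q(f)$ and $\lambda_M$, and the last one also contains the bordism class. Spectral Q-forms are defined in terms of modules over $\Sph[\Omega B] = \Sigma^{\infty}_+ \Omega B$, and they have a moduli space $\cQ$.

The other ingredient is the hermitian K-theory space
\[
\cGW(B,\theta) = \bigl( \colim_g B\Aut(H^g) \bigr)^+ ,
\]
where $\Aut(H^g)$ is the space of simple isometries of the hyperbolic quadratic form of rank $2g$ over $\Sph[\Omega B]$. We write $\GW_i = \GW_i(B,\theta)$ for its homotopy groups. Our main result is the following.

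\begin{thm} \label{thm:main}
Let $q \geq 3$, and let $W$ be a $2q$-dimensional $\theta$-manifold with $q$-connected structure map. The homotopy fibre of $E : \cM \rightarrow \cQ$ over $E(W)$ has the same Postnikov $(q{-}3)$-type as $\Omega \cGW(B,\theta)$. Hence there is an exact sequence, based at $W$ and $E(W)$,
\begin{multline*}
\pi_{q-2}\cM \rightarrow \pi_{q-2}\cQ \rightarrow \GW_{q-2} \rightarrow \pi_{q-3}\cM \rightarrow \cdots \\
\cdots \rightarrow \pi_1\cM \rightarrow \pi_1\cQ \rightarrow \GW_1 \rightarrow \pi_0\cM \rightarrow \pi_0\cQ .
\end{multline*}
\end{thm}

The last terms concern the diffeomorphism classification, the preceding ones concern mapping class groups, and so on. The homotopy groups of $\cQ$ are a problem in stable homotopy theory, and those of $\cGW$ are governed by algebraic K- and L-theory (Remark \ref{rem:gw}).

There is also a version in the shape of the classical surgery sequence. For a compact connected manifold $M$, let $\cS^t(M)$ be the space of manifolds $W$ equipped with a simple homotopy equivalence $W \rightarrow M$ and a bundle map $TW \rightarrow TM$ covering it, both the identity on the boundary. Its base point component is that of $\hAut_{\partial}(TM)/\Diff_{\partial}(M)$.

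\begin{thm} \label{thm:str}
Let $M$ be a compact connected $2q$-manifold, $q \geq 3$, and let $\GW_i = \GW_i(M,TM)$. There is an exact sequence
\begin{multline*}
\pi_{q-2}\cS^t(M) \rightarrow \pi_{q-2}(M^{-TM}) \rightarrow \GW_{q-2} \rightarrow \pi_{q-3}\cS^t(M) \rightarrow \cdots \\
\cdots \rightarrow \pi_1(M^{-TM}) \rightarrow \GW_1 \rightarrow \pi_0\cS^t(M) \rightarrow \pi_0(M^{-TM}) .
\end{multline*}
\end{thm}

We give two applications. Farrell and Hsiang \cite{FH} proved the next statement in the concordance stable range.

\begin{thm} \label{thm:asph}
Let $M$ be a closed oriented aspherical $2q$-manifold. Suppose that the assembly maps for the algebraic K- and L-theory of $\Z[\pi_1 M]$ are rational isomorphisms. Then
\[
\pi_j \Diff(M) \otimes \Q = 0 \quad \text{for } 2 \leq j \leq q-4 .
\]
\end{thm}

The hypothesis holds, for example, if $M$ is non-positively curved \cite{BL, Wegner}.

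The second application comes from one step of the proof, which works in every dimension and needs less connectivity. Here we use stable bundle maps to $\theta$, that is, normal maps in the sense of \cite{Kreck, Nagy}.

\begin{thm} \label{thm:third}
Let $n \geq 5$ and $3k \geq n+2$. Let $W, W' \rightarrow B$ be normal $(k{-}1)$-smoothings of compact $n$-manifolds that agree on their common boundary. If their spectral Q-forms are isomorphic, then $W'$ is obtained from $W$ by the action of an element of $L^s_{n+1}(\Z[\pi_1 B], w_1)$. In particular, $W$ and $W'$ are diffeomorphic if $B$ is simply-connected and $n$ is even.
\end{thm}

\begin{rem}
The spectral Q-form is a finer invariant than the homological one, so our results do not contain Nagy's theorem. We also do not determine the image of $\pi_0\cM \rightarrow \pi_0\cQ$.
\end{rem}

\subsection{Background}

Classical surgery describes block diffeomorphisms \cite{Wall, Quinn}. Weiss and Williams \cite{WW} passed from block automorphisms to actual ones by combining L-theory with the algebraic K-theory of spaces. Their main theorem is for homeomorphisms, and they also discuss the smooth case. Their combination of K- and L-theory is interpreted as hermitian K-theory in \cite{CDH}. The shape of Theorem \ref{thm:str} is the one suggested by their work, although we do not compare our maps with theirs.

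That approach is confined to the concordance stable range. For a general $n$-manifold, Igusa's lower bound \cite{Igusa} for this range is $\min(\frac{n-4}{3}, \frac{n-7}{2})$. Our range is $\frac{n-6}{2}$, and our proof uses neither Igusa's theorem nor the stable parametrised h-cobordism theorem.

The idea of extracting unstable information from stable moduli spaces goes back to Weiss \cite{Weiss} and Kupers \cite{Kupers}. For discs, Krannich \cite{Krannich} and Kupers and Randal-Williams \cite{KRW} used it to obtain rational results far beyond our range. The closest earlier result is that of Bustamante and Randal-Williams \cite{BRW}. They study $S^1 \times D^{2q-1}$ in degrees up to $q-2$ by comparing a plus construction with the hermitian K-theory of $\Z[\Z]$. As far as we know, no description in such a range was available for an arbitrary even-dimensional manifold.

In a different direction, Nagy \cite{Nagy2} studies which isomorphisms of Q-forms are induced by diffeomorphisms. This corresponds to the image of $\pi_1\cM \rightarrow \pi_1\cQ$ in our setting.

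\subsection{Extended surgery in families}

We factor $E$ as $\cM \rightarrow \cP \rightarrow \cQ$, where $\cP$ is the moduli space of simple homotopy types with a Pontryagin--Thom class. The proof has three steps.

First we show that $\cP \rightarrow \cQ$ is highly connected on spaces of isomorphisms. The obstruction to destabilising a stable map is a Hopf invariant, as in Klein's work \cite{Klein}. Poincar\'e duality shows that in our range it is detected on the fundamental class.

Next we show that the fibre $F(W)$ of $\cM \rightarrow \cP$ does not change, in our range, when handles of index at least $q$ are attached to $W$. This uses classical surgery and Morlet's disjunction lemma. It does not identify $F(W)$, but it allows us to let the genus tend to infinity.

Finally we take $B$ to be the manifold itself. A Q-form then splits into a bordism class and a quadratic form on the surgery kernel; this is a version of Ranicki's quadratic construction \cite{Ranicki}. By \cite{GRW}, the stabilised manifolds with a fixed bordism class form an acyclic space. It fibres over $\colim B\Aut(H^g)$, with fibre approximately $F(W)$. We show that this fibration extends over the plus construction, in the manner of \cite{Berrick}, and this identifies $F(W)$ with $\Omega\cGW$.

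\medskip

Section \ref{s:alg} contains the algebra. The three steps occupy Section \ref{s:mfd}, Section \ref{s:str} and Sections \ref{s:stab}--\ref{s:proof} respectively. Theorem \ref{thm:third} is proved at the end of Section \ref{s:str}, and Theorem \ref{thm:asph} in Section \ref{s:asph}.

Manifolds are smooth. We work with the $\infty$-categories of spaces and spectra, so fibres, quotients and colimits are homotopy invariant ones. A map is \emph{$r$-connected} if its fibres are $(r{-}1)$-connected. A square is \emph{$r$-cartesian} if its map to the pullback is $r$-connected. A spectrum is \emph{$r$-connective} if its homotopy groups vanish below degree $r$. We write $\Map$ for mapping spaces and $\map$ for mapping spectra.

\section{Spectral Q-forms} \label{s:alg}

\subsection{Preliminaries}

Let $\cA$ be the $\infty$-category of spectra $C$ with an augmentation $\epsilon : C \rightarrow \Sph$. We write $K$ for the fibre of $\epsilon$, and $D_2K = (K \otimes K)_{hC_2}$. The functor $\Sigma^{\infty}_+$ from spaces to $\cA$ has a right adjoint $\Omega^{\infty}_1$, where $\Omega^{\infty}_1 C$ is the space of sections of $\epsilon$.

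\begin{defin}
Let $T$ be the $2$-excisive approximation \cite{Goodwillie} of the functor $\Sigma^{\infty}_+\Omega^{\infty}_1$ from $\cA$ to spectra. The approximation map has an adjoint $u : \Omega^{\infty}_1 C \rightarrow \Omega^{\infty} TC$.

The functors $C \mapsto C$ and $C \mapsto C \otimes C$ are $2$-excisive. So the counit and the diagonal induce natural maps $p : TC \rightarrow C$ and $TC \rightarrow C \otimes C$. For a space $Y$ and $C = \Sigma^{\infty}_+Y$, the unit $Y \rightarrow \Omega^{\infty}_1 C$ induces a section $\Delta : C \rightarrow TC$ of $p$.
\end{defin}

\begin{lem} \label{lem:T}
a) There is a natural fibre sequence $D_2K \rightarrow TC \xrightarrow{p} C$. In particular $T\Sph = \Sph$. The map $TC \rightarrow C \otimes C$ restricts to the norm map on $D_2K$.

b) If $K$ is $k$-connective and $k \geq 1$, then $\Sigma^{\infty}_+\Omega^{\infty}_1 C \rightarrow TC$ is $3k$-connected.
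\end{lem}

\begin{proof}
If $\epsilon$ has a section, then $\Sigma^{\infty}_+\Omega^{\infty}_1 C = \Sph \oplus \Sigma^{\infty}\Omega^{\infty}K$. The Taylor tower of $\Sigma^{\infty}\Omega^{\infty}$ has layers $(K^{\otimes j})_{h\Sigma_j}$, it converges for $1$-connective $K$, and the diagonal induces the norm on its second layer \cite{AK}. Homogeneous functors on $\cA$ are determined by their restrictions to objects with a section \cite[\S 6.1.2]{Lurie}, so the layers have this description for every $C$. This proves a). In b) a section exists, and the layers with $j \geq 3$ are $3k$-connective.
\end{proof}

The next lemma is a base point free form of the metastable description of a space by its Hopf invariant (compare \cite{Klein}).

\begin{lem} \label{lem:hopf}
Let $Y$ be a $(k{-}1)$-connected space, $k \geq 2$, and let $C = \Sigma^{\infty}_+Y$. The natural square
\[
\xymatrix{
Y \ar[r] \ar[d] & \Omega^{\infty}_1 C \ar[d]^-{u} \\
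\Omega^{\infty} C \ar[r]^-{\Delta} & \Omega^{\infty} TC
}
\]
is $(3k{-}2)$-cartesian.
\end{lem}

\begin{proof}
Choose a base point, so that $\Omega^{\infty}_1 C = QY = \Omega^{\infty}\Sigma^{\infty}Y$. The pullback is the fibre of the composition
\[
QY \rightarrow QY/Y \rightarrow \Omega^{\infty}\Sigma^{\infty}(QY/Y) \rightarrow \Omega^{\infty}\cof(\Delta) .
\]
The map $Y \rightarrow QY$ is $(2k{-}1)$-connected by Freudenthal's theorem, and $Y \rightarrow *$ is $k$-connected. By the Blakers--Massey theorem, the map from $Y$ to the fibre of the first arrow is $(3k{-}2)$-connected. The second arrow is $(4k{-}1)$-connected by Freudenthal's theorem, and the third is $3k$-connected by Lemma \ref{lem:T} b). So composing with these two changes the fibre by a $(3k{-}1)$-connected map.
\end{proof}

\subsection{Definitions}

Let $\Sp_B$ be the $\infty$-category of spectra parametrised over $B$, or equivalently of $\Sph[\Omega B]$-modules. Let $\Sph_B$ be the constant sphere spectrum. We apply $\otimes$, $D_2$ and $T$ fibrewise. For $N \in \Sp_B$ let
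\[
\Gamma(N) = \colim_B \, (S^{-\theta} \otimes N) .
\]
If $N$ is $r$-connective, then $\Gamma(N)$ is $(r{-}n)$-connective. For a map $X \rightarrow B$, let $C_X \in \Sp_B$ be obtained by applying $\Sigma^{\infty}_+$ to the homotopy fibres. It is augmented over $\Sph_B$, and $\Gamma(C_X)$ is the Thom spectrum $X^{-\theta}$.

The manifold $P$ has a Pontryagin--Thom class $\rho_P \in \Omega^{\infty}\Sigma\Gamma(C_P)$. Only $P \rightarrow B$ and $\rho_P$ enter the definitions below.

\begin{defin}
For an object $N$ under $C_P$, let $Z(N)$ be the fibre of the boundary map $\Omega^{\infty}\Gamma(N/C_P) \rightarrow \Omega^{\infty}\Sigma\Gamma(C_P)$ over $\rho_P$.
\end{defin}

Equivalently, $Z(N)$ is the space of nullhomotopies of the image of $\rho_P$ in $\Omega^{\infty}\Sigma\Gamma(N)$. If it is non-empty, it is a torsor under $\Omega^{\infty}\Gamma(N)$.

Let $\pi = \pi_1 B$. Extension of scalars along $\Sph[\Omega B] \rightarrow \Z\pi$ turns an object of $\Sp_B$ into a chain complex. A \emph{basis} of a compact object is an equivalence of this complex with a finite based free complex, up to simple equivalence. An equivalence of based objects is \emph{simple} if its Whitehead torsion is zero.

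\begin{defin}
A \emph{spectral Q-form} consists of a based compact object $C \in \Sp_B$, a factorisation $C_P \rightarrow C \xrightarrow{\epsilon} \Sph_B$ of the augmentation of $C_P$, and a point $\psi \in Z(TC)$. Here $TC$ lies under $C_P$ via $C_P \xrightarrow{\Delta} TC_P \rightarrow TC$.

An \emph{isomorphism} is a simple equivalence $g : C \rightarrow C'$ under $C_P$ and over $\Sph_B$, with a path from $T(g)\psi$ to $\psi'$. The resulting $\infty$-groupoid is $\cQ$.
\end{defin}

\subsection{The space $\cGW(B,\theta)$}

In this subsection $n=2q$ and $q \geq 3$.

\begin{defin}
A \emph{quadratic form} is a based compact object $K \in \Sp_B$ with a point $\kappa \in \Omega^{\infty}\Gamma(D_2K)$. Let $\cU$ be the $\infty$-groupoid of quadratic forms and simple isometries.
\end{defin}

Quadratic forms can be added. They can also be pushed forward along a map $j : B' \rightarrow B$ covered by a bundle map, using the left Kan extension $j_!$ and the natural map $j_!D_2K \rightarrow D_2 j_!K$.

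Suppose that $B$ is a point and $K$ is a sum of $r$ copies of $\Sigma^q\Sph$. Then $\pi_0\Gamma(D_2K)$ is the group of coinvariants of $\Z^r \otimes \Z^r$ under $(-1)^q$ times the flip. This is the group of classical $(-1)^q$-quadratic forms on the dual of $\Z^r$. Let $H$ be the hyperbolic form with $r=2$. For general $B$, let $H$ be its pushforward along a base point. Put
\[
U = \colim_m B\Aut(H^{2m}) ,
\]
where automorphisms are taken in $\cU$.

\begin{lem} \label{lem:perfect}
The commutator subgroup of $\pi_1U$ is the normal closure of the even permutations of the summands $H^2$. It is perfect.
\end{lem}

\begin{proof}
The group of finitely supported even permutations is perfect. So its normal closure is perfect and lies in the commutator subgroup. Given $a,b \in \pi_0\Aut(H^{2m})$, choose an even permutation $\sigma$ that moves the first $m$ summands off themselves. Then $a$ commutes with $\sigma b \sigma^{-1}$, so $[a,b]$ is trivial modulo the normal closure.
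\end{proof}

\begin{defin}
Let $\cGW(B,\theta) = U^+$ be the plus construction with respect to this subgroup.
\end{defin}

\begin{lem} \label{lem:gw-conn}
If $j : B' \rightarrow B$ is $q$-connected, then $\Omega\cGW(B',j^*\theta) \rightarrow \Omega\cGW(B,\theta)$ is $(q{-}2)$-connected.
\end{lem}

\begin{proof}
Let $K$ be the object underlying $H^g$. The spectra $\map(K,K)$ and $\Gamma(K \otimes K)$ are finite sums of copies of $\Sph[\Omega B]$. So $j$ induces $(q{-}1)$-connected maps on $\map(K,K)$ and on $\Gamma(D_2K) = \Gamma(K \otimes K)_{hC_2}$. The space $\Aut(H^g)$ is a fibre of a map from the simple invertible components of $\Map(K,K)$ to $\Omega^{\infty}\Gamma(D_2K)$. Hence the map on $\Aut(H^g)$ is $(q{-}2)$-connected, and the map on $U$ is $(q{-}1)$-connected. The latter is an isomorphism on $\pi_1$, so the map on $U^+$ is a pushout of it and is $(q{-}1)$-connected too.
\end{proof}

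\begin{rem} \label{rem:gw}
By Hebestreit and Steimle \cite{HS}, $\cGW(B,\theta)$ is a covering space of a component of the Grothendieck--Witt space of quadratic forms over $\Sph[\Omega B]$. The covering arises from our use of simple isometries. By \cite{CDH} the Grothendieck--Witt spectrum is an extension of the L-theory spectrum by the homotopy orbits of the duality involution on K-theory, and this extension splits after inverting $2$. The K-theory is Waldhausen's $A(B)$. The L-groups are Wall's, by the algebraic $\pi$--$\pi$ theorem \cite{WW2}. So for $i \geq 2$
\[
\GW_i \otimes \Q \cong \bigl( L_{2q+i}(\Z\pi,w_1) \otimes \Q \bigr) \oplus \bigl( A_i(B) \otimes \Q \bigr)^{C_2} .
\]
We use this only in Section \ref{s:asph}.
\end{rem}

\subsection{Q-forms over a manifold}

In this subsection $B$ is a compact connected $n$-manifold with non-empty boundary $P$, and $\theta = TB$. We allow any $\rho_P$ whose Hurewicz image is the fundamental class of $P$. The object $\Sph_B$ is compact and has a preferred basis.

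\begin{lem} \label{lem:dual}
Let $z \in Z(\Sph_B)$, and let $N$ be an object under $C_P$. Then $s \mapsto s_*z$ is an equivalence from the space of maps $s : \Sph_B \rightarrow N$ under $C_P$ to $Z(N)$.
\end{lem}

\begin{proof}
The Hurewicz image of $z$ is the fundamental class of $(B,P)$, because its boundary is that of $P$. By Atiyah duality, $z$ is therefore the Pontryagin--Thom class of $B$ multiplied by an automorphism of $\Sph_B$. So evaluation at $z$ is an equivalence $\map(\Sph_B/C_P,N) \rightarrow \Gamma(N)$.

A map $s$ under $C_P$ is a nullhomotopy of the composition $\Sigma^{-1}(\Sph_B/C_P) \rightarrow C_P \rightarrow N$. Evaluation at $z$ carries this composition to the image of $\rho_P$ in $\Omega^{\infty}\Sigma\Gamma(N)$, whose nullhomotopies form $Z(N)$.
\end{proof}

\begin{prop} \label{prop:split}
There is an equivalence $\cQ \simeq Z(\Sph_B) \times \cU$.
\end{prop}

\begin{proof}
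Given a Q-form $(C,\epsilon,\psi)$, let $\rho = p_*\psi \in Z(C)$ and $z = \epsilon_*\rho \in Z(\Sph_B)$. A \emph{splitting} is a section $s$ of $\epsilon$ under $C_P$, together with a path from $s_*z$ to $\rho$ in the fibre of $Z(C) \rightarrow Z(\Sph_B)$ over $z$. By Lemma \ref{lem:dual}, applied to $C$ and to $\Sph_B$, the space of splittings is contractible. So we may include a splitting in the data.

Then $C = \Sph_B \oplus K$, and bases of $C$ correspond to bases of $K$. The fibre of $Z(TC) \rightarrow Z(C)$ over $\rho$ is a torsor under $\Omega^{\infty}\Gamma(D_2K)$ by Lemma \ref{lem:T} a), and it contains $T(s)z$. So the remaining datum $\psi$ is equivalent to the difference
\[
\kappa = \psi - T(s)z \in \Omega^{\infty}\Gamma(D_2K) .
\]
We send the Q-form to $(z,(K,\kappa))$. The inverse sends $(z,(K,\kappa))$ to $\Sph_B \oplus K$ with $\psi = T(s)z + \kappa$.
\end{proof}

We call $(K,\kappa)$ the \emph{kernel form}.

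\section{The Q-form of a manifold} \label{s:mfd}

In this section $n$ is arbitrary, and stable bundle maps to $\theta$ suffice.

The Pontryagin--Thom construction gives a $\theta$-manifold $W$ a point $\rho_W \in Z(C_W)$. It is defined in families and is compatible with gluing along boundaries. Atiyah duality with twisted coefficients (see \cite{MS}) says that the diagonal of $\rho_W$ induces, for every $N \in \Sp_B$, an equivalence
\begin{equation} \label{eq:duality}
\map(C_W/C_P,N) \simeq \Gamma(C_W \otimes N) .
\end{equation}
Its composition with $\epsilon \otimes 1 : \Gamma(C_W \otimes N) \rightarrow \Gamma(N)$ is evaluation at $\rho_W$.

\begin{defin}
The spectral Q-form of $W$ is $E(W) = (C_W, \epsilon, \Delta_*\rho_W)$, with the basis given by a triangulation.
\end{defin}

\begin{defin}
Let $\cP$ be the $\infty$-groupoid whose objects are the $\theta$-manifolds, and whose isomorphisms are simple homotopy equivalences $f : W \rightarrow W'$ under $P$ and over $B$, together with a path from $f_*\rho_W$ to $\rho_{W'}$.
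\end{defin}

The map $E$ factors as $\cM \rightarrow \cP \rightarrow \cQ$.

\begin{prop} \label{prop:destab}
Suppose that the structure maps of $W$ and $W'$ are $k$-connected, where $k \geq 2$. Then
\[
\Iso_{\cP}(W,W') \rightarrow \Iso_{\cQ}(E(W),E(W'))
\]
is $(3k{-}n{-}2)$-connected.
\end{prop}

\begin{proof}
Write $C = C_W$ and $C' = C_{W'}$. The fibres $K$ and $K'$ of their augmentations are $k$-connective. Consider the following diagram, in which all maps are taken under $P$ or $C_P$. The lower vertical arrows are evaluation at $\rho_W$.
\[
\xymatrix@C=45pt{
\Map_B(W,W') \ar[r] \ar[d] & \Map_{\Sph_B}(C,C') \ar[d]^-{g \mapsto T(g)\Delta} \\
\Map(C,C') \ar[r]^-{\Delta} \ar[d] & \Map(C,TC') \ar[d] \\
Z(C') \ar[r]^-{\Delta} & Z(TC')
}
\]

Apply Lemma \ref{lem:hopf} to the homotopy fibres of $W' \rightarrow B$, pull the resulting square of fibrations back to $W$, and take sections relative to $P$. By adjunction and the naturality of $u$, this gives the upper square. The pair $(W,P)$ has dimension $n$, so the upper square is $(3k{-}2{-}n)$-cartesian.

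The section $\Delta$ splits $TC'$ as $C' \oplus D_2K'$, with $C_P$ mapping to the first summand. So the lower square is the product of a square whose horizontal arrows are identities with the square
\[
\xymatrix{
{*} \ar[r] \ar[d] & \Map(C/C_P, D_2K') \ar[d] \\
{*} \ar[r] & \Omega^{\infty}\Gamma(D_2K') .
}
\]
By \eqref{eq:duality}, the right hand arrow is $\Omega^{\infty}$ of a map with fibre $\Gamma(K \otimes D_2K')$. This spectrum is $(3k{-}n)$-connective. Hence the lower square is $(3k{-}n{-}1)$-cartesian, and the outer rectangle is $(3k{-}n{-}2)$-cartesian.

Take the vertical fibres of the rectangle over $\rho_{W'}$ and $\Delta_*\rho_{W'}$. We get a $(3k{-}n{-}2)$-connected map from the space of maps $f$ with a path $f_*\rho_W \simeq \rho_{W'}$ to the space of maps $g$ with a path $T(g)\psi \simeq \psi'$. Every $f$ over $B$ is an isomorphism on $\pi_1$, because $k \geq 2$. So $f$ is a simple homotopy equivalence if and only if the induced map $C \rightarrow C'$ is a simple equivalence. Restricting to these components proves the statement.
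\end{proof}

\begin{defin}
For a $\theta$-manifold $W \in \cM$, let $F(W)$ be the fibre of $\cM \rightarrow \cP$ over $W$.
\end{defin}

\begin{cor} \label{cor:fibre}
Let $n=2q$ and $q \geq 3$. The map from $F(W)$ to the fibre of $\cM \rightarrow \cQ$ over $E(W)$ is $(q{-}2)$-connected.
\end{cor}

\begin{proof}
Restrict $\cP$ to manifolds with $q$-connected structure map. By Proposition \ref{prop:destab} with $k=q$, the space of paths between any two points in the fibre of $\cP \rightarrow \cQ$ is $(q{-}3)$-connected. So this fibre is $(q{-}2)$-connected. The fibre of $\cM \rightarrow \cQ$ maps to it with fibre $F(W)$.
\end{proof}

\section{Structure spaces} \label{s:str}

A point of $F(W)$ consists of a manifold $W'$, a simple homotopy equivalence $f : W' \rightarrow W$, a bundle map $TW' \rightarrow TW$ covering it, and a path from $f_*\rho_{W'}$ to $\rho_W$, all relative to the boundary. So $F(W)$ does not depend on $(B,\theta)$, and there is a fibre sequence
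\begin{equation} \label{eq:tang}
F(W) \rightarrow \cS^t(W) \rightarrow \Omega^{\infty}(W^{-TW}) ,
\end{equation}
whose second map is $f_*\rho_{W'} - \rho_W$. Extension by the identity makes $F$ functorial for codimension $0$ embeddings.

We recall two classical results. Let $\cS(W)$ be the space of simple homotopy equivalences $W' \rightarrow W$ relative to the boundary, and let $\tilde{\cS}(W)$ be its block version.

\begin{thm}[Wall \cite{Wall}, Quinn \cite{Quinn}] \label{thm:quinn}
Let $W$ be compact and connected, of dimension $n \geq 5$. The fibre $\tilde F(W)$ of the normal invariant $\tilde{\cS}(W) \rightarrow \Map_{\partial}(W,G/O)$ is an infinite loop space with $\pi_i \tilde F(W) = L^s_{n+1+i}(\Z[\pi_1W],w_1)$. These identifications are natural for codimension $0$ embeddings.
\end{thm}

By the uniqueness of the Spivak fibration, $\Map_{\partial}(W,G/O)$ is the space of stable vector bundles $\eta$ on $W$ together with a fundamental class in $\Omega^{\infty}(W^{-\eta}/P^{-\eta})$, both standard on the boundary. The normal invariant of $f$ is the pair $((f^{-1})^*TW', f_*\rho_{W'})$. So a nullhomotopy of the normal invariant is a stable bundle map covering $f$ together with a path from $f_*\rho_{W'}$ to $\rho_W$.

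The second result is a consequence of Morlet's disjunction lemma. It holds without any stabilisation. We write $\Conc(W)$ for the space of concordances of $W$ relative to the boundary.

\begin{thm}[Burghelea--Lashof--Rothenberg {\cite[Chapter 3]{BLR}}] \label{thm:blr}
Let $W$ be compact, of dimension at least $6$. If $W^+$ is obtained from $W$ by attaching handles of index at least $i$, where $i \geq 3$, then $\Conc(W) \rightarrow \Conc(W^+)$ is $(i{-}3)$-connected.
\end{thm}

\begin{prop} \label{prop:handles}
Let $W$ be a compact connected manifold of dimension $n=2q \geq 6$.

a) If $W^+$ is obtained from $W$ by attaching handles of index at least $q$, then $F(W) \rightarrow F(W^+)$ is $(q{-}2)$-connected.

b) The group $\pi_1F(W)$ is solvable.
\end{prop}

\begin{proof}
Let $F^{\st}(W)$ be the fibre of $\cS(W) \rightarrow \Map_{\partial}(W,G/O)$. It differs from $F(W)$ only in that the bundle map is stable. Let $\Sect(W)$ be the space of reductions of the stable tangent bundle of $W$ to dimension $n$, relative to the boundary. It is the space of sections of a bundle with fibre $O/O(n)$. There is a natural fibre sequence
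\begin{equation} \label{eq:unst}
F(W) \rightarrow F^{\st}(W) \rightarrow \Sect(W) .
\end{equation}

Let $X_s(W)$ be the quotient of the block diffeomorphism group of $W \times I^s$ by its diffeomorphism group, both relative to the boundary. This space is connected. The fibre of $F^{\st}(W) \rightarrow \tilde F(W)$ over a point represented by $W'$ is $X_0(W')$. Since the block concordance space is contractible, there are natural fibre sequences (see \cite{Hatcher})
\begin{equation} \label{eq:hatcher}
X_{s+1}(W) \rightarrow B\Conc(W \times I^s) \rightarrow X_s(W) .
\end{equation}

a) By Theorem \ref{thm:blr}, the map $B\Conc(W \times I^s) \rightarrow B\Conc(W^+ \times I^s)$ is $(q{-}2)$-connected for every $s$. We claim that $X_s(W) \rightarrow X_s(W^+)$ is $j$-connected for all $s$ and all $0 \leq j \leq q-2$. For $j=0$ this holds because the spaces are connected. The step from $j-1$ to $j$ follows from \eqref{eq:hatcher}. The same argument applies to any $W'$ with the same boundary as $W$, with the same handles attached.

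The handles do not change $\pi_1$, so $\tilde F(W) \rightarrow \tilde F(W^+)$ is an equivalence by Theorem \ref{thm:quinn}. Therefore $F^{\st}(W) \rightarrow F^{\st}(W^+)$ is $(q{-}2)$-connected.

The space $O/O(n)$ is $(n{-}1)$-connected, and the cocores of the handles have dimension at most $q$. So the space of sections over the added cobordism, relative to $\partial W^+$, is $(q{-}1)$-connected. The map $\Sect(W) \rightarrow \Sect(W^+)$ is the inclusion of a fibre of the restriction to this space, so it is $(q{-}1)$-connected. Now use \eqref{eq:unst}.

b) By the sequences above, $\pi_1F(W)$ has a subnormal series whose factors are subquotients of $\pi_2\Sect(W)$, $\pi_0\Conc(W)$ and $\pi_1\tilde F(W)$. The first and last are abelian. By Theorem \ref{thm:blr} with $i=3$, every element of $\pi_0\Conc(W)$ can be supported in a neighbourhood of a $2$-skeleton. This neighbourhood can be isotoped off itself, so $\pi_0\Conc(W)$ is abelian as well.
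\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:third}]
We have $k \geq 2$ and $3k-n-2 \geq 0$. By Proposition \ref{prop:destab}, the isomorphism of Q-forms lifts to an isomorphism $f : W' \rightarrow W$ in $\cP$. As $f$ is a map over $B$, it is covered by a stable bundle map, and we are given a path from $f_*\rho_{W'}$ to $\rho_W$. So the normal invariant of $f$ is trivial, and the first statement follows from Theorem \ref{thm:quinn}. The second holds because the odd L-groups of $\Z$ vanish.
\end{proof}

\section{Stabilisation} \label{s:stab}

Throughout this section $M$ is a compact connected $2q$-manifold with non-empty boundary $P$, and $q \geq 3$. We take $B=M$ and $\theta = TM$. Fix a disc $D \subset P$, and trivialise $\theta$ over $D$ by its coordinates.

Stabilisation will change the bundle map $TP \oplus \R \rightarrow \theta$ over $D$, and hence $\rho_P$. It will not change the inclusion $P \rightarrow B$ or the Hurewicz image of $\rho_P$, so Proposition \ref{prop:split} always applies. For a $\theta$-manifold $W$ we write $z_W \in Z(\Sph_B)$ and $\cK(W) \in \cU$ for the two components of $E(W)$.

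\subsection{Blocks}

\begin{defin}
Let $J = D \times [0,1]$. A \emph{block} is a compact $(q{-}1)$-connected framed manifold $V$ with boundary $\partial J$, whose framing is standard on $D \times \{0\} \cup \partial D \times [0,1]$. The framing on $D \times \{1\}$ is its \emph{top framing}, a point of $\Map_{\partial}(D,GL_n(\R))$.
\end{defin}

A block is a $TJ$-manifold over the contractible manifold $J$, so it has a kernel form $\cK(V)$. Let $j : J \rightarrow D \subset B$ be the projection.

Let $W$ be a $\theta$-manifold whose boundary structure is standard over $D$. We form $W \natural V$ by attaching a collar $P \times [0,1]$ to $W$ and replacing $J$ by $V$ in it. In the same way we can insert blocks over disjoint smaller discs in $D$, either into a collar of $W$ or into $J$ itself.

\begin{lem} \label{lem:add}
There is an equivalence $\cK(W \natural V) \simeq \cK(W) \oplus j_!\cK(V)$. It is natural in $W \in \cP$ and in the block $V$, also when the top framing varies. The same holds for the insertion of several blocks.
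\end{lem}

\begin{proof}
As a space over $B$, the manifold $W \natural V$ is $W \cup_D V$. So $C = C_{W \natural V}$ is the pushout of $C_W$ and $j_!C_V$ under $C_D$. Likewise $\Sph_B$ is the pushout of $\Sph_B$ and $j_!\Sph_J$ under $C_D$. Hence the fibre of the augmentation of $C$ is $K = K_W \oplus j_!K_V$. The class $\rho_{W \natural V}$ is obtained by gluing $\rho_W$ and $\rho_V$, and its image $z$ by gluing $z_W$ and $z_V$.

Choose splittings $s_W$ and $s_V$ as in Proposition \ref{prop:split}; these are contractible choices. They are maps under the boundaries, so they agree on $C_D$ and glue to a splitting $s$ of $W \natural V$.

The maps $TC_W \rightarrow TC$ and $j_!TC_V \rightarrow TC$ agree on $C_D$, and so give a gluing map
\[
Z(TC_W) \times Z(TC_V) \rightarrow Z(TC) .
\]
By the naturality of $\Delta$, it sends $(\Delta_*\rho_W, \Delta_*\rho_V)$ to $\Delta_*\rho_{W \natural V}$. By the construction of $s$, it sends $(T(s_W)z_W, T(s_V)z_V)$ to $T(s)z$. It is equivariant for the sum map $\Gamma(D_2K_W) \oplus \Gamma(D_2K_V) \rightarrow \Gamma(D_2K)$. Taking differences gives $\kappa = \kappa_W \oplus j_!\kappa_V$.

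Every step is natural, and uses only the image of $W$ in $\cP$. The argument for several blocks is the same.
\end{proof}

Make $J \# (S^q \times S^q)$ a block, with a framing that is admissible in the sense of \cite{GRW}. For example, view it as a plumbing of two copies of $S^q \times D^q$, and pull back the framing of $\R^{2q}$ along an immersion that is a standard embedding on each copy. Let $V_1$ consist of two copies of this block side by side.

\begin{lem} \label{lem:block}
We have $\cK(V_1) \cong H^2$.
\end{lem}

\begin{proof}
The kernel form of $J \# (S^q \times S^q)$ is a classical $(-1)^q$-quadratic form of rank $2$. By Lemma \ref{lem:T} a), its symmetrisation is the diagonal of the fundamental class, which is dual to the intersection form. If $q$ is even, the form is therefore hyperbolic. If $q$ is odd, it is nonsingular, so the sum of two copies has Arf invariant zero and is hyperbolic.
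\end{proof}

\subsection{The stabilised moduli spaces}

Choose disjoint discs $D_1, D_2, \ldots$ in $D$. Let $V_m$ be the block with a copy of $V_1$ over each of $D_1, \ldots, D_m$, and let $M_m = M \natural V_m$. Write $\cM_m$ and $Z_m$ for $\cM$ and $Z(\Sph_B)$ formed with the boundary structure of $M_m$. The form $\cK(M)$ is zero, so $\cK(M_m) \cong H^{2m}$.

By Lemmas \ref{lem:add} and \ref{lem:block}, inserting $V_1$ over $D_{m+1}$ gives commutative squares
\begin{equation} \label{eq:ladder}
\vcenter{\xymatrix{
\cM_m \ar[r] \ar[d]_-{E} & \cM_{m+1} \ar[d]^-{E} \\
Z_m \times \cU \ar[r] & Z_{m+1} \times \cU .
}}
\end{equation}
The bottom map is the product of an equivalence $Z_m \rightarrow Z_{m+1}$ and the map $- \oplus H^2$.

The space $Z_m$ is a torsor under $\Omega^{\infty}\Gamma(\Sph_B) = \Omega^{\infty}MT\theta$, and $W \mapsto z_W$ is the parametrised Pontryagin--Thom map. The cobordisms that we attach are $(q{-}1)$-connected relative to both ends, and each contains a punctured $S^q \times S^q$ with admissible structure. So they form a $\theta$-end, and the following theorem applies.

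\begin{thm}[Galatius--Randal-Williams {\cite[Theorem 1.5]{GRW}}] \label{thm:grw}
The map $\colim_m \cM_m \rightarrow \colim_m Z_m$ is acyclic, that is, its fibres have the integral homology of a point.
\end{thm}

Let $G_m$ be the fibre of $\cM_m \rightarrow Z_m \times \cU$ over $E(M_m)$. We write $\tau$ for the Postnikov truncation $\tau_{\leq q-3}$.

\begin{lem} \label{lem:const}
The maps $F(M) \rightarrow G_0 \rightarrow G_1 \rightarrow \cdots$ become equivalences after applying $\tau$.
\end{lem}

\begin{proof}
The square \eqref{eq:ladder} factors through the corresponding map on $\cP$, by Lemma \ref{lem:add}. So the maps $F(M_m) \rightarrow G_m$ are compatible with stabilisation. They are $(q{-}2)$-connected by Corollary \ref{cor:fibre}. The manifold $M_{m+1}$ is obtained from $M_m$ by attaching $q$-handles, so $F(M_m) \rightarrow F(M_{m+1})$ is $(q{-}2)$-connected by Proposition \ref{prop:handles} a).
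\end{proof}

\begin{lem} \label{lem:monodromy}
Let $m \geq 5$, and let $\sigma \in \pi_1(\cU,H^{2m})$ be an even permutation of the summands $H^2$. The monodromy of $(1,\sigma) \in \pi_1(Z_m \times \cU)$ on $\tau G_m$ is homotopic to the identity.
\end{lem}

\begin{proof}
The space of unordered configurations of $m$ small discs in $D$ has fundamental group $\Sigma_m$. Inserting $V_1$ over each disc maps it to the moduli space of blocks. By Lemma \ref{lem:add}, a loop of configurations induces the corresponding permutation of the kernel form.

The top framing changes along such a loop. This defines a homomorphism from $\Sigma_m$ to $\pi_1\Map_{\partial}(D,GL_n(\R))$, which is abelian. So every even permutation is induced by a loop of blocks with constant top framing. The alternating group is perfect, so $\sigma$ is induced by such a loop $\gamma$ that is a product of commutators of such loops. The group $\pi_1Z_m$ is abelian. Hence the loop $M \natural \gamma$ in $\cM_m$ lies over $(1,\sigma)$.

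Gluing on $\gamma(t)$ gives a loop of maps $\cM_0 \rightarrow \cM_m$, covering a loop of maps $Z_0 \times \cU \rightarrow Z_m \times \cU$. On fibres it gives a homotopy between the stabilisation map $G_0 \rightarrow G_m$ and its composition with the monodromy of $(1,\sigma)$. The statement follows, because $\tau G_0 \rightarrow \tau G_m$ is an equivalence by Lemma \ref{lem:const}.
\end{proof}

\section{Proof of the main theorems} \label{s:proof}

\begin{thm} \label{thm:F}
For every compact connected $2q$-manifold $M$, $q \geq 3$, there is a based equivalence
\[
\tau_{\leq q-3} F(M) \simeq \tau_{\leq q-3} \, \Omega\cGW(M,TM) .
\]
\end{thm}

\begin{proof}
Removing an open disc from $M$ changes neither side, by Proposition \ref{prop:handles} a) and Lemma \ref{lem:gw-conn}. So we may assume that $\partial M \neq \emptyset$, and use the notation of Section \ref{s:stab}.

Let $A_m$ be the fibre of $\cM_m \rightarrow Z_m$ over $z_{M_m}$, and let $A = \colim_m A_m$. By Theorem \ref{thm:grw} the space $A$ is acyclic. In particular it is connected and $\pi_1A$ is perfect.

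By \eqref{eq:ladder}, the kernel form maps $A$ to the colimit of the sequence $\cU \rightarrow \cU \rightarrow \cdots$ given by adding $H^2$. The image lies in the component of the base point, which is $U$. So we have a fibre sequence
\[
G \rightarrow A \rightarrow U , \quad \text{where } G = \colim_m G_m .
\]
By Lemma \ref{lem:const}, $\tau G \simeq \tau F(M)$. Let $\bar A \rightarrow U$ be the fibrewise truncation, whose fibre is $\tau G$. The map $A \rightarrow \bar A$ is $(q{-}2)$-connected.

The fibration $\bar A \rightarrow U$ is classified by a map $U \rightarrow B\hAut(\tau G)$. On fundamental groups this map kills the even permutations, by Lemma \ref{lem:monodromy}. By Lemma \ref{lem:perfect} it kills the commutator subgroup, so it factors through $U^+$. We obtain a pullback square of fibrations with fibre $\tau G$:
\[
\xymatrix{
\bar A \ar[r] \ar[d] & A' \ar[d] \\
U \ar[r] & U^+ .
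}
\]
The top map is acyclic, because the bottom one is.

We claim that $A'$ is $(q{-}2)$-connected. Since $q-2 \geq 1$, the space $A'$ is connected and $\pi_1A \rightarrow \pi_1\bar A \rightarrow \pi_1A'$ is surjective. So $\pi_1A'$ is perfect. It also lies in an exact sequence
\[
\pi_1(\tau G) \rightarrow \pi_1A' \rightarrow \pi_1U^+ ,
\]
whose first term is solvable by Proposition \ref{prop:handles} b) and whose last term is abelian. A perfect solvable group is trivial, so $A'$ is simply-connected. Moreover $\tilde H_i(A) \rightarrow \tilde H_i(\bar A) \cong \tilde H_i(A')$ is surjective for $i \leq q-2$, so these groups vanish. The claim follows from the Hurewicz theorem.

Therefore the first map in the fibre sequence $\Omega U^+ \rightarrow \tau G \rightarrow A'$ is $(q{-}2)$-connected. It induces an equivalence $\tau \Omega U^+ \simeq \tau G \simeq \tau F(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
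By Corollary \ref{cor:fibre}, the fibre of $E$ over $E(W)$ has the $(q{-}3)$-type of $F(W)$. By Theorem \ref{thm:F} this is the $(q{-}3)$-type of $\Omega\cGW(W,TW)$. The structure map $W \rightarrow B$ is $q$-connected, so by Lemma \ref{lem:gw-conn} it is also that of $\Omega\cGW(B,\theta)$. The exact sequence is the homotopy sequence of $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:str}]
Apply Theorem \ref{thm:F} to the homotopy sequence of \eqref{eq:tang}.
\end{proof}

\section{Aspherical manifolds} \label{s:asph}

\begin{proof}[Proof of Theorem \ref{thm:asph}]
Let $n=2q$, $\pi = \pi_1M$ and $3 \leq i \leq q-3$. In this proof all groups are tensored with $\Q$.

We have $\pi_j(M^{-TM}) = H_{n+j}(M) = 0$ for $j>0$. So Theorem \ref{thm:str} gives $\pi_i\cS^t(M) \cong \GW_{i+1}$. We compute this group with Remark \ref{rem:gw}. By the hypothesis on L-theory and Poincar\'e duality,
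\[
L_{n+i+1}(\Z\pi) \cong \bigoplus_{r \in \Z} H^{4r-i-1}(M) .
\]
Since $M$ is aspherical, $A_{i+1}(M) \cong K_{i+1}(\Z\pi)$. By the hypothesis on K-theory this is $\bigoplus_s H_{i+1-s}(M) \otimes K_s(\Z)$. As in \cite{FH}, duality acts trivially on $H_*(M)$ and on $K_0(\Z)$, and by $-1$ on $K_s(\Z)$ for $s>0$. So the invariant part is $H_{i+1}(M) \cong H^{n-i-1}(M)$. Thus
\begin{equation} \label{eq:rank}
\pi_i\cS^t(M) \cong H^{n-i-1}(M) \oplus \bigoplus_{r \in \Z} H^{4r-i-1}(M) .
\end{equation}

Next consider the fibre sequence
\[
\cS^t(M) \rightarrow \cS(M) \rightarrow \Map(M,BO(n)) ,
\]
whose second map records the tangent bundle. Rationally, $BSO(n)$ is a product of Eilenberg--MacLane spaces given by the Euler class and the Pontryagin classes $p_1, \ldots, p_{q-1}$. Since $n+i+1 < 4q$, the group $\pi_{i+1}\Map(M,BO(n))$ is also isomorphic to the right hand side of \eqref{eq:rank}.

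We claim that $\pi_j\cS(M) \rightarrow \pi_j\Map(M,BO(n))$ is zero for $j \geq 2$. An element of the source is represented by a smooth $M$-bundle over $S^j$ with a fibre homotopy trivialisation. We have to compare the characteristic classes of its vertical tangent bundle with those of the product bundle. The Euler classes agree, because the vertical Euler class is the restriction of the fibrewise diagonal class and so is a fibre homotopy invariant. The normal invariant in $\pi_j\Map(M,G/O)$ has trivial surgery obstruction, and so it vanishes by the injectivity of the assembly map. Hence the Pontryagin classes agree too.

We therefore have a short exact sequence
\[
0 \rightarrow \pi_{i+1}\Map(M,BO(n)) \rightarrow \pi_i\cS^t(M) \rightarrow \pi_i\cS(M) \rightarrow 0 .
\]
Its first two terms have the same finite dimension, so $\pi_i\cS(M) = 0$.

The base point component of $\cS(M)$ is that of $\hAut(M)/\Diff(M)$. As $M$ is aspherical, $\pi_j\hAut(M) = 0$ for $j \geq 2$. Hence $\pi_{i-1}\Diff(M) \cong \pi_i\cS(M) = 0$.
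\end{proof}

\end{document}
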